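\documentclass[12pt, a4paper, reqno, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}
  \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
  \newtheorem{defn}[thm]{Definition}
  \newtheorem{assump}[thm]{Assumption}
  \newtheorem{rmk}[thm]{Remark}

\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\CH{\mathcal{H}}
\newcommand\CG{\mathcal{G}}
\newcommand\vph{\varphi}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\eps{\varepsilon}
\newcommand\w{\wedge}
\newcommand\iip[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Siu's theorem on almost complex manifolds]{Siu's theorem for positive currents on \\ almost complex manifolds}
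\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Siu's analyticity theorem for closed positive currents of bidimension $(1,1)$ on an arbitrary smooth almost complex manifold: the points where the Lelong number is at least $c>0$ form a pseudoholomorphic curve together with a locally finite set. We also obtain Siu's decomposition formula for strongly positive currents of every bidimension. The proofs compare the current with itself along the diagonal, using quantitative forms of the first cousin principle and of the intersecting planes lemma. In degree two, the results extend to every smooth calibration.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The Lelong number $\Theta_T(x)$ of a closed positive current $T$ is its density at the point $x$. On a complex manifold, the \emph{upper level sets}
\[E_c(T):=\{x:\Theta_T(x)\geq c\},\qquad c>0,\]
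are analytic subvarieties. This was proved by Siu \cite{Siu74} in 1974, after work of Bombieri \cite{Bom70}, King \cite{Kin71}, Harvey and King \cite{HK72}, and Skoda \cite{Sko72}. It implies \emph{Siu's decomposition formula}, which writes $T$ as a series of multiples of subvarieties plus a diffuse remainder. Both results are basic tools of complex geometry (see \cite[Chapter III]{Dem}).

Positive currents\footnote{The definitions are collected in Section 2.} make sense on any almost complex manifold. They arise there as normalized limits of pseudoholomorphic curves, and as the obstructions to taming symplectic forms \cite{Sul76}. One would therefore like to know whether Siu's theorem needs integrability. The classical proofs use it in an essential way. They attach a plurisubharmonic potential to $T$, and then solve a $\bar\partial$-equation to find holomorphic functions vanishing on $E_c(T)$. A generic almost complex structure has no non-constant holomorphic functions, even locally.

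For \emph{integral} currents of bidimension $(1,1)$, the answer is known. They are pseudoholomorphic curves, by the work of Taubes \cite{Tau96}, Rivi\`ere and Tian \cite{RT09}, and De Lellis, Spadaro, and Spolaor \cite{DSS}. The problem for general positive currents of bidimension $(1,1)$ was raised by Bellettini \cite{Bel15}. As a first step, he proved that the tangent cone is unique at those points where the Lelong number does not jump above all nearby values. Elkhadhra \cite{Elk10} proved extension and support theorems along an almost complex submanifold given in advance. For tamed four-manifolds, a decomposition formula is discussed by Tan, Wang, Zhou, and Zhu \cite[Appendix B]{TWZZ}. To our knowledge, Siu's theorem has remained open on general almost complex manifolds. We prove it here in bidimension $(1,1)$, in every ambient dimension and with no compactness or taming hypothesis.

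\begin{assump}\label{A1}
$(M,J)$ is a smooth almost complex manifold of real dimension $2n$, equipped with a smooth $J$-invariant metric $g$. The integer $p$ satisfies $1\leq p\leq n-1$, and $T$ is a closed (strongly) positive current of bidimension $(p,p)$ on $M$.
\end{assump}

Our main theorem is the following.

\begin{thm}[Siu's Theorem without Integrability]\label{siu}
Let $T$ be as in Assumption \ref{A1} with $p=1$. For every $c>0$, the set $E_c(T)$ is the union of a (possibly empty) $J$-holomorphic curve and a locally finite set.
\end{thm}

The curve is supplied by our second theorem, which holds for all $p$.

\begin{thm}[Decomposition Formula]\label{decomp}
Let $T$ be as in Assumption \ref{A1}. There are at most countably many distinct numbers $\lambda_j>0$, and mutually singular positive integral cycles $X_j$ of multiplicity one, such that
\[T=\sum_j\lambda_jX_j+R,\]
where $R$ is a closed positive current with $\CH^{2p}(\{\Theta_R>0\})=0$. For each $c>0$, the supports of the $X_j$ with $\lambda_j\geq c$ form a locally finite family.
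\end{thm}

\begin{rmk}
By Spolaor's theorem \cite{Spo19}, $\spt X_j$ is a $J$-complex submanifold outside a closed set of dimension at most $2p-2$. When $p=1$, both theorems carry over to currents calibrated by an arbitrary smooth $2$-form (Corollary \ref{degtwo}). When $p\geq2$, we make no claim about the structure of the lower dimensional part of $E_c(T)$.
\end{rmk}

The proof shares a rigidity property of calibrated planes with the argument by which Dimler and Lee \cite{DL25} obtain uniqueness in the Plateau problem (see \cite[Section 2]{DDH} for an almost K\"ahler case). By the \emph{first cousin principle}, a calibration is stationary at each plane that it calibrates. This leads to their \emph{intersecting planes lemma}: two calibrated planes with a common hyperplane are equal. Hence two calibrated sheets that meet along a hypersurface are tangent there, and unique continuation shows that they coincide.

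A positive current need not be made of sheets, so we compare all pairs of tangent planes at once. In other words, we study $T\times T$ near the diagonal. For complex $p$-planes $\xi$ and $\xi'$, the intersecting planes lemma says that the map $(e,e')\mapsto e'-e$ on $\xi\times\xi'$ cannot have real rank $2p+1$. Quantitatively, its $(2p+2)$-dimensional Jacobian controls the squared angle between the planes (Lemma \ref{IPL}). This Jacobian can be estimated by Stokes' theorem, because the error caused by non-integrability vanishes to first order (Lemma \ref{expand}). The outcome is a flux estimate (Proposition \ref{flux}), which takes the place of unique continuation. We use it twice. With a constant weight, it shows that $\Theta_T$ is constant along $T$, and Theorem \ref{decomp} follows. With a weight that vanishes at $k$ points of $E_c(R)$, it gives $kc^2\leq o(k)$, so these points cannot accumulate.

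Some of the ingredients have well-known counterparts on complex manifolds. Products of currents near the diagonal are the subject of Dinh and Sibony's theory of densities \cite{DS18}. Lelong numbers with respect to a weight, and self-intersection inequalities involving their powers, are due to Demailly \cite{Dem87, Dem92}. Counting points of large Lelong number against growth goes back to Bombieri \cite{Bom70}.

Section 2 fixes notation and states the results that we quote. Section 3 contains the estimates for $T\times T$. The two theorems are proved in Section 4, which ends with comments on their hypotheses. Section 5 treats general calibrations of degree two.

\section{\textbf{Preliminaries}}

Our references for this section are \cite{HL82, Sim83, Dem}.

\subsection{Positive cycles}
Put $\om(v,v'):=g(Jv,v')$ and $\vph:=\om^p/p!$. These forms need not be closed. The corresponding constant forms on $\BC^n$ (or $\BC^{n+1}$) are $\om_0$ and $\vph_0$. By Wirtinger's inequality, $\vph$ has comass one, and its contact set $\CG(\vph)$ is the bundle of complex $p$-planes with their complex orientations. We identify an oriented plane with its unit simple multivector.

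\begin{defn}[Positive Cycle]
A $2p$-dimensional current $T$ is \emph{positive of bidimension $(p,p)$} if there is a Radon measure $V$ on $\CG(\vph)$ such that
\[T(\psi)=\int\iip{\psi_x}{\xi}\,dV(x,\xi)\]
for all test forms $\psi$. If also $\partial T=0$, we call $T$ a \emph{positive cycle}.
\end{defn}

These are the positive $\vph$-currents of \cite{HL82}, known as strongly positive currents in complex analysis. For $p=1$, all the usual notions of positivity agree. The projection $\mu$ of $V$ to $M$ is the mass measure $\|T\|$. It satisfies $T(f\vph)=\int f\,d\mu$, so it depends additively on $T$. By mollification, a positive cycle satisfies $T(d\psi)=0$ whenever $\psi$ has compact support and both $\psi$ and $d\psi$ are continuous. We refer to this as Stokes' theorem.

A \emph{first cousin} of a plane $e_1\w\cdots\w e_{2p}$, written in an orthonormal basis, is obtained by replacing one $e_i$ with a unit normal vector. The first cousin principle states that a form of comass one vanishes on the first cousins of every plane in its contact set (see \cite[Lemma 4.1]{DL25}).

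\subsection{Densities}\label{local}
Let $Y$ be a compactly supported vector field with flow $F_t$, and let $\xi\in\CG(\vph)$. The function $t\mapsto|F_{t*}\xi|-\iip{F_t^*\vph}{\xi}$ has a minimum at $t=0$. Differentiating and using Cartan's formula gives
\[\int\dv_\xi Y\,dV=T(d\iota_Y\vph+\iota_Yd\vph)=T(\iota_Yd\vph).\]
So $V$ is a varifold whose mean curvature is locally bounded in terms of $(M,J,g)$. The monotonicity formula (\cite[Section 5.1]{All72} or \cite[Sections 17 and 40]{Sim83}, after an isometric embedding) then shows that the \emph{Lelong number}
\[\Theta_T(x):=\lim_{r\to0}\frac{p!\,\mu(\{y:\dist_g(x,y)<r\})}{\pi^pr^{2p}}\]
exists everywhere and is upper semi-continuous. Moreover, if $K'$ is a compact neighborhood of a compact set $K$, there is a constant $C_K$, independent of $T$, with
\begin{equation}\label{massbound}
\Theta_T\leq C_K\|T\|(K')\quad\text{on }K.
\end{equation}

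Our estimates are local. Fix coordinates centered at a point of $M$, and put $B:=B_{4r_0}(0)$ with $r_0$ small. Balls and distances are Euclidean from now on. The letter $C$ denotes constants that may depend on $J$, $g$, $T$, $r_0$, and fixed test forms, but never on the parameters $r$, $k$, $\delta$, $t$ below. For $y\neq x$ and a plane $\xi'$ at $y$, set
\[a(x,y,\xi'):=\dist\Big(\frac{y-x}{|y-x|},\,\xi'\Big).\]
The monotonicity formula, with its remainder term, gives for all $x\in B$ and $r>0$
\begin{equation}\label{mono}
\mu(B\cap B_r(x))\leq Cr^{2p},\qquad \int_{y\in B}\frac{a(x,y,\xi')^2}{|x-y|^{2p}}\,dV(y,\xi')\leq C.
\end{equation}
Here the passage to coordinates changes $a$ by a bounded factor and a term $O(|x-y|)$, which the first inequality makes harmless.

Choose complex linear isometries $A(x):(\BR^{2n},J_x,g_x)\to\BC^n$ that depend smoothly on $x$, and define the \emph{difference map}
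\[\Phi(x,y):=A(x)(y-x).\]
Then $|\Phi|$ is comparable to $|x-y|$, and $|\Phi(x,y)|/\dist_g(x,y)\to1$ as $y\to x$.

\subsection{Integral cycles}\label{integral}
Let $X$ be a positive cycle. By \cite[Theorem 3.2]{Sim83},
\begin{equation}\label{hausdorff}
c\,\CH^{2p}(E)\leq\|X\|(E)\quad\text{for every Borel set }E\subset E_c(X).
\end{equation}
A locally normal current whose density is positive almost everywhere with respect to its mass measure is rectifiable \cite[Theorem 32.1]{Sim83}. Thus, if $\Theta_X=1$ holds $\|X\|$-a.e., then $X$ is an integral cycle of multiplicity one. In that case $\Theta_X\geq1$ on all of $\spt X$, by upper semi-continuity.

Positive integral cycles are semicalibrated by $\vph$, so the next theorem is a special case of the main result of \cite{DSS}.

\begin{thm}[{cf. \cite{RT09, DSS}}]\label{regularity}
Let $X$ be a positive integral cycle of bidimension $(1,1)$. Outside a locally finite set, $\spt X$ is a smooth embedded $J$-invariant surface on which $X$ has locally constant multiplicity.
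\end{thm}

By a \emph{$J$-holomorphic curve} we mean the support of such a cycle.

\subsection{Logarithmic poles}
We write $d^cf:=-df\circ J$, so that $df+i\,d^cf$ is complex linear and $dd^c\log|z|=2\pi\delta_0$ on $\BC$. The first lemma is due to Chirka (see \cite{IR04}). We recall its proof because we need uniformity in the pole.

\begin{lem}[Chirka's Function]\label{chirka}
There is a constant $\Lambda$ such that the following holds if $r_0$ is small. For each $x_*\in B$, the function $u:=\log|z|+\Lambda|z|$, where $z:=\Phi(x_*,\cdot)$, satisfies $dd^cu(e,Je)\geq0$ for all tangent vectors $e$ of $B\setminus\{x_*\}$.
\end{lem}
\begin{proof}
In the coordinates $z$ we have $J=i+O(|z|)$ and $|DJ|\leq C$, where $C$ does not depend on $x_*$ or on small $r_0$. Hence, for $|e|=1$,
\[dd^cf(e,Je)=D^2f(e,e)+D^2f(ie,ie)+O(|Df|+|z||D^2f|).\]
The right side is at least $-C/|z|$ for $f=\log|z|$, and at least $1/|z|-C$ for $f=|z|$. Take $\Lambda=2C$, and then take $r_0$ so small that $|z|\leq1/(2C)$ on $B$.
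\end{proof}

The second lemma concerns the standard complex structure only.

\begin{lem}\label{residue}
Let $T_0$ be a positive cycle of bidimension $(1,1)$ in $\BC^n$ with $\|T_0\|(B_s(0))=\pi\vartheta s^2$ for all $s>0$. Let $q$ be a positive definite Hermitian form on $\BC^n\times\BC^n$, and put $\ell_0:=\frac12\log q$. If $\zeta_0\geq0$ is a test function equal to one near the origin, then
\[-(T_0\times T_0)(d\zeta_0\w d^c\ell_0\w dd^c\ell_0)\geq4\pi^2\vartheta^2.\]
\end{lem}
\begin{proof}
By Fubini's theorem, $\|T_0\times T_0\|(B_s(0))=\frac12\pi^2\vartheta^2s^4$. So $T_0\times T_0$ has Lelong number $\vartheta^2$ at the origin. The left side of the inequality is the integral of $\zeta_0$ against the positive measure $(T_0\times T_0)\w(dd^c\ell_0)^2$. The atom of this measure at the origin is $4\pi^2$ times the Lelong number computed in linear coordinates orthonormal for $q$ \cite[Section III.5]{Dem}. Lelong numbers do not depend on the choice of holomorphic coordinates \cite[Section III.7]{Dem}.
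\end{proof}

\section{\textbf{The product current near the diagonal}}

Give $B\times B$ the product metric, the product almost complex structure (still called $J$), and the form $\Om:=\om\oplus\om$. The current $S:=T\times T$ is a positive cycle, and
\[S(\psi)=\iint\iip{\psi_{(x,y)}}{\xi\times\xi'}\,dV(x,\xi)\,dV(y,\xi').\]
The symbol $\iint$ always denotes integration against $V\times V$ over $B\times B$ or an indicated subset. In pointwise estimates, forms are restricted to the complex $2p$-plane $\xi\times\xi'$, and $4p$-forms are identified with numbers. By \eqref{mono}, $\mu$ has no atoms, the diagonal is a null set, and for small $\delta>0$
\begin{equation}\label{kernels}
\iint_{|\Phi|<\delta}|\Phi|^{-s}\leq C_s\delta^{2p-s}\quad(0\leq s<2p),\qquad \iint(|\Phi|+\delta)^{-2p}\leq C|\log\delta|.
\end{equation}

\subsection{Weighted forms}
Differentiating $\Phi$ gives
\begin{equation}\label{dPhi}
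d\Phi(e,e')=A(x)(e'-e)+O(|\Phi||e|).
\end{equation}
Since $A(x)J_x=iA(x)$ and $J_y-J_x=O(|\Phi|)$, the antilinear part of $d\Phi$ is $O(|\Phi|)$.

A \emph{weight} is a $C^2$ function $w:B\to[0,1]$ with finitely many zeros, such that $|d\sqrt w|\leq C_0$ away from them. Our constants may depend on $C_0$, but not otherwise on $w$. Regard $w$ and $u:=\frac12\log w$ as functions of the first variable $x$, and define
\[\rho:=(|\Phi|^2+w)^{1/2},\qquad\ell:=\log\rho,\qquad\eta:=\frac{\im\,(d\Phi\cdot\overline\Phi)+\frac12d^cw}{\rho^2},\]
\[\alpha:=\tfrac12d\eta,\qquad\beta:=\frac{w\,dd^cu}{2\rho^2}.\]
The form $\eta$ is $C^1$ wherever $\rho>0$. It would equal $d^c\ell$ if $\Phi$ were holomorphic.

At a point with $w(x)>0$, put $Z:=(\Phi,\sqrt w)\in\BC^{n+1}$, and let $\Pi$ be the orthogonal projection onto the complex hyperplane $Z^\perp$. Consider the real linear maps
\[D:=\big(d\Phi,\ \sqrt w\,(du+i\,d^cu)\big),\qquad Q:=\rho^{-1}\,\Pi\circ D.\]
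Write $Q=L+N$, where $L$ is complex linear and $N$ is antilinear.

\begin{lem}\label{formula}
Wherever $w>0$, we have $\alpha=Q^*\om_0+\beta$ and
\[|L|+|d\ell|+|\eta|\leq C/\rho,\qquad|N|+|\eta-d^c\ell|\leq C.\]
\end{lem}
\begin{proof}
The definitions give $|Z|=\rho$ and $D\cdot\overline Z=\rho^2(d\ell+i\eta)$. The map $D$ is bounded and its antilinear part is $O(|\Phi|)$. This proves the estimates, since $\eta-d^c\ell$ is controlled by the antilinear part of $d\ell+i\eta$. Next,
\[d(\rho^2\eta)=2\Phi^*\om_0+2w\,du\w d^cu+w\,dd^cu=2D^*\om_0+2\rho^2\beta,\]
so $\alpha=\rho^{-2}D^*\om_0-d\ell\w\eta+\beta$. Splitting $D$ along $\BC Z\oplus Z^\perp$ shows that $\rho^{-2}D^*\om_0=d\ell\w\eta+Q^*\om_0$.
\end{proof}

\subsection{Rigidity of complex planes}
Let $s_1\geq\cdots\geq s_{2p}\geq0$ be the singular values of the complex linear map $L|_{\xi\times\xi'}$. As a real linear map, it has the singular values $s_1,s_1,s_2,s_2,\ldots$. Let $\sigma_j$ be the $j$-th elementary symmetric function of $s_1^2,\ldots,s_{2p}^2$, with $\sigma_0=1$. The form $P:=L^*\om_0$ is $J$-invariant, and diagonalizing it gives
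\begin{equation}\label{sigma}
P^j\w\Om^{2p-j}=j!\,(2p-j)!\,\sigma_j,\qquad|P^j|\leq C\sigma_j\leq C\rho^{-2j}.
\end{equation}

The cancellation in \eqref{second} below is the first cousin principle for linear maps: an antilinear perturbation does not change the K\"ahler Jacobian to first order.

\begin{lem}\label{expand}
On $\xi\times\xi'$ we have
\begin{align}
\big|(Q^*\om_0)^p-P^p\big|&\leq C\big(\sigma_p^{1/2}\rho^{1-p}+\rho^{2-2p}\big),\label{first}\\
\big|(Q^*\om_0)^{p+1}\w\Om^{p-1}-(p+1)!\,(p-1)!\,\sigma_{p+1}\big|&\leq C(\sigma_0+\cdots+\sigma_p).\label{second}
\end{align}
\end{lem}
\begin{proof}
Expand $(L+N)^*(\om_0^j)$ by multilinearity. Since $|N|\leq C$, the part of degree $m$ in $N$ is at most $C$ times the norm of the real exterior power $\bigwedge^{2j-m}L$. The list of real singular values shows that
\[\big|{\textstyle\bigwedge^{2l}}L\big|\leq\sigma_l,\qquad\big|{\textstyle\bigwedge^{2l-1}}L\big|\leq(\sigma_l\sigma_{l-1})^{1/2}.\]
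For $j=p$, this and \eqref{sigma} give \eqref{first}. For $j=p+1$, the parts with $m\geq2$ are bounded by the right side of \eqref{second}. The part with $m=1$ is $(p+1)P^p\w b$, where
\[b(E,E'):=\om_0(LE,NE')+\om_0(NE,LE').\]
Pulling back by $J$ changes the sign of $b$, while it preserves $P$, $\Om$, and every form of top degree on $\xi\times\xi'$. Hence $P^p\w b\w\Om^{p-1}=0$.
\end{proof}

We measure the angle between two planes by
\[\tau(\xi,\xi'):=\max\{\dist(e,\xi'):e\in\xi,\ |e|=1\}.\]

\begin{lem}[Quantitative Intersecting Planes Lemma]\label{IPL}
Let $w\equiv r^2$ with $r$ small. Wherever $|\Phi|\leq r$, we have
\[\tau(\xi,\xi')^2\leq C\big(r^{2p+2}\sigma_{p+1}+r^2\big).\]
\end{lem}
\begin{proof}
Here $\rho\leq\sqrt2\,r$, and $|\Pi(v,0)|\geq|v|/\sqrt2$ for all $v\in\BC^n$. By \eqref{dPhi} and $|N|\leq C$,
\[r|L(e,e')|\geq C^{-1}|e'-e|-Cr(|e|+|e'|).\]
Restricting to $\{0\}\times\xi'$ gives $s_p\geq1/(Cr)$. Now let $e\in\xi$ be a unit vector that realizes $\tau$. For $s\in\BR$ and $e'\in\xi'$, we have $|e'-se|\geq\tau|s|$ and $|e'-se|\geq|e'|-|s|$. Therefore $3|e'-se|\geq\tau(|s|+|e'|)$. The space $\BR e\times\xi'$ has real dimension $2p+1$, and the $(2p+1)$-st real singular value of $L$ is $s_{p+1}$. So $rs_{p+1}\geq\tau/C-Cr$. The lemma follows, because $\sigma_{p+1}\geq s_p^{2p}s_{p+1}^2$.
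\end{proof}

We will also use the first cousin principle in the following approximate form. Write $v^\flat$ for the real covector dual to $v$.

\begin{lem}\label{cousin}
Let $\xi_0$ be an oriented real $2p$-plane in $\BC^n$ within distance $\eps$ of $\CG(\vph_0)$, and let $\perp$ denote the component normal to $\xi_0$. Then for all $v,Y\in\BC^n$,
\[|\iip{v^\flat\w\vph_0}{Y\w\xi_0}|\leq|Y^\perp|\big(|v^\perp|+C\eps|v|\big).\]
\end{lem}
\begin{proof}
We have $Y\w\xi_0=Y^\perp\w\xi_0$. Expand the pairing in an orthonormal basis of $\xi_0$. One term is $v^\flat(Y^\perp)\iip{\vph_0}{\xi_0}$, which is at most $|v^\perp||Y^\perp|$ in size. Each of the others is bounded by $|v||Y^\perp|$ times the value of $\vph_0$ on a first cousin of $\xi_0$. That cousin lies within $C\eps$ of a first cousin of a complex plane, on which $\vph_0$ vanishes.
\end{proof}

\subsection{The flux estimate}
We now let the weight degenerate at an exponential rate.

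\begin{defn}[Admissible Weights]
Let $O\subset B\times B$ be open. A sequence of weights $w_k$ with a common constant $C_0$ is \emph{admissible on $O$} if
\[\rho_k\geq e^{-C_0k}\ \text{ on }O,\qquad\text{and}\qquad\eps_k:=\sup_{O\cap\{w_k>0\}}\rho_k|\beta_k|\to0.\]
\end{defn}

\begin{prop}[Flux Estimate]\label{flux}
Let $w_k$ be admissible on $O$. For each compact $K\subset O$, the integrals $\iint_K\sigma_p$ stay bounded as $k\to\infty$. For each smooth $(2p-1)$-form $\psi$ with compact support in $O$,
\[\limsup_{k\to\infty}\frac1k\,\big|S(\psi\w\eta_k\w\alpha_k^p)\big|\leq C\int_B\Theta_T\,d\mu.\]
\end{prop}
\begin{proof}
We take $k$ large and drop it from the notation. By Lemma \ref{formula} and \eqref{first}, almost everywhere over $O$ we have $|\alpha|\leq C\rho^{-2}$ and
\begin{equation}\label{G}
|\alpha^p-P^p|\leq CG,\qquad G:=\sigma_p^{1/2}\rho^{1-p}+\rho^{2-2p}+\eps_k\rho^{1-2p}\leq C|\Phi|^{1-2p}.
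\end{equation}

We first bound $\sigma_p$. Let $\chi\geq0$ be a test function on $O$. By \eqref{sigma}, \eqref{G}, and Stokes' theorem applied to $\chi\,\Om^p\w\eta\w\alpha^{p-1}$,
\[\iint\chi\,\sigma_p\leq C\,\big|S(\chi\,\Om^p\w\alpha^p)\big|+C\iint\chi G\leq C\iint(\chi+|d\chi|)\,|\Phi|^{1-2p}.\]
Choose $\chi$ equal to one on $K$. Then \eqref{kernels} gives the first assertion. Next multiply $\chi$ by a cutoff that equals one for $|\Phi|\leq\delta$, vanishes for $|\Phi|\geq2\delta$, and has gradient at most $C/\delta$. This gives
\begin{equation}\label{near}
\iint_{K\cap\{|\Phi|\leq\delta\}}\sigma_p\leq C\big(m(\delta)+\delta\big),\qquad m(\delta):=\delta^{-2p}\iint_{|\Phi|\leq2\delta}1.
\end{equation}
By \eqref{mono} and dominated convergence, $\limsup_{\delta\to0}m(\delta)\leq C\int_B\Theta_T\,d\mu$.

Now let $K:=\spt\psi$ and $\psi':=J^*\psi$. Since $J^*d^c\ell=d\ell$ and $J^*P=P$, we have $\psi\w d^c\ell\w P^p=\psi'\w d\ell\w P^p$ on $\xi\times\xi'$. Lemma \ref{formula} and \eqref{G} therefore give
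\[|\psi\w\eta\w\alpha^p-\psi'\w d\ell\w\alpha^p|\leq C(\sigma_p+G/\rho).\]
By Stokes' theorem, $|S(\psi'\w d\ell\w\alpha^p)|=|S(\ell\,d\psi'\w\alpha^p)|$. Hence
\begin{equation}\label{three}
|S(\psi\w\eta\w\alpha^p)|\leq C\iint_K\Big((1+|\ell|)\,G+\frac G\rho+(1+|\ell|)\,\sigma_p\Big).
\end{equation}
We estimate the three terms in turn. Since $|\ell|\leq C+|\log|\Phi||$, the first integral is bounded by \eqref{kernels} and \eqref{G}. Admissibility and \eqref{kernels} give $\iint_K\rho^{-2p}\leq Ck$. So, by the Cauchy--Schwarz inequality,
\[\iint_K\frac G\rho\leq C\sqrt k+C+C\eps_kk=o(k).\]
For the third term, use $|\ell|\leq C|\log\delta|$ where $|\Phi|>\delta$. Where $|\Phi|\leq\delta$, use $|\ell|\leq Ck$ and \eqref{near}. The result is
\[\iint_K(1+|\ell|)\,\sigma_p\leq C|\log\delta|+Ck\big(m(\delta)+\delta\big).\]
Divide \eqref{three} by $k$, let $k\to\infty$, and then let $\delta\to0$.
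\end{proof}

For the rest of the paper, fix a test function $\zeta:B\times B\to[0,1]$ equal to one on $B_{2r_0}(0)\times B_{2r_0}(0)$.

\begin{cor}[Tilt Estimate]\label{tilt}
For $r=2^{-k}$ and $k$ large,
\[\iint_{|x|<r_0,\ |\Phi|\leq r}\tau(\xi,\xi')^2\leq Ck\,r^{2p+2}.\]
\end{cor}
\begin{proof}
The constant weights $w_k=4^{-k}$ have $\beta_k=0$, and they are admissible on $B\times B$. The integrals $\iint\zeta\sigma_j$ are bounded for $j<p$ by \eqref{sigma} and \eqref{kernels}, and for $j=p$ by Proposition \ref{flux}. So \eqref{second}, Stokes' theorem, and Proposition \ref{flux} give
\begin{align*}
\iint\zeta\,\sigma_{p+1}&\leq C+C\,\big|S(\zeta\,\Om^{p-1}\w\alpha_k^{p+1})\big|\\
&\leq C+C\,\big|S(d(\zeta\,\Om^{p-1})\w\eta_k\w\alpha_k^p)\big|\leq Ck.
\end{align*}
Now apply Lemma \ref{IPL} and \eqref{mono}.
\end{proof}

\section{\textbf{Structure of the upper level sets}}

\subsection{Proof of Theorem \ref{decomp}}
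The main step is to show that the Lelong number does not vary along $T$.

\begin{prop}[Constancy of the Lelong Number]\label{constancy}
For every bounded Borel function $F:[0,\infty)\to\BR$, the current $F(\Theta_T)\,T$ is closed.
\end{prop}
\begin{proof}
The statement is local, so it suffices to prove it in $B_{r_0}(0)$. Choose a smooth function $f\geq0$ on $[0,\infty)$ that is constant on $[0,\frac14]$, vanishes on $[1,\infty)$, and satisfies $\int_{\BR^{2p}}f(|v|^2)\,dv=1$. For small $r$ and $|x|<r_0$, define
\[\gamma_r:=r^{-2p}f(|v|^2/r^2)\,\vph_0\quad\text{on }\BC^n,\qquad\theta_r(x):=T\big(\Phi(x,\cdot)^*\gamma_r\big).\]
The functions $\theta_r$ are smooth. Since $\iip{\vph_0}{A(x)\xi'}=1+O(r)$ where $|\Phi|\leq r$, they are uniformly bounded and converge to $\Theta_T$ at every point as $r\to0$.

Let $\xi$ be a complex $p$-plane at $x$, and let $e\in\xi$ be a unit vector. The derivative of $\Phi(x,\cdot)$ with respect to $x$ in the direction $e$ is $Y\circ\Phi(x,\cdot)$, where $Y$ is an affine vector field on $\BC^n$ with $Y(v)=-A(x)e+O(|v|)$. Cartan's formula and $\partial T=0$ give
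\[d\theta_r(e)=T\big(\Phi(x,\cdot)^*\iota_Yd\gamma_r\big),\qquad d\gamma_r=2r^{-2p-2}f'(|v|^2/r^2)\,v^\flat\w\vph_0.\]
We apply Lemma \ref{cousin} with $v=\Phi(x,y)$ to the plane $A(x)\xi'$. It lies within $Cr$ of the complex plane $A(y)\xi'$. Moreover, $|Y^\perp|\leq C(\tau+r)$ and $|v^\perp|\leq Cra$. Therefore
\[\big|d\theta_r|_\xi\big|\leq Cr^{-2p-1}\int_{r/2<|\Phi|<r}(\tau+r)(a+r)\,dV(y,\xi').\]
Take $r=2^{-k}$ and integrate in $(x,\xi)$. The Cauchy--Schwarz inequality and Corollary \ref{tilt} yield
\begin{equation}\label{gradient}
\int_{|x|<r_0}\big|d\theta_r|_\xi\big|\,dV\leq C\sqrt{k\,b_k},\qquad b_k:=r^{-2p}\iint_{r/2<|\Phi|<r}(a^2+r^2).
\end{equation}
The regions of integration for different $k$ are disjoint, so $\sum_kb_k<\infty$ by \eqref{mono}. As the harmonic series diverges, $kb_k\to0$ along a subsequence.

Suppose that $F$ is smooth, and let $\psi$ be a test form on $B_{r_0}(0)$. Then
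\[T\big(F(\theta_r)\,d\psi\big)=-T\big(F'(\theta_r)\,d\theta_r\w\psi\big).\]
Along the subsequence, the right side tends to zero by \eqref{gradient}, and the left side tends to $T(F(\Theta_T)\,d\psi)$. This proves the claim for smooth $F$. The class of functions for which it holds is closed under bounded pointwise limits, so it contains every bounded Borel function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
For $c>0$ and a Borel set $I\subset[c,\infty)$, put
\[X_I:=\mathbf 1_I(\Theta_T)\,\Theta_T^{-1}\,T.\]
By Proposition \ref{constancy}, this is a positive cycle. The Lebesgue--Besicovitch differentiation theorem for $\mu$ shows that its density equals one $\|X_I\|$-almost everywhere. By Section \ref{integral}, $X_I$ is an integral cycle of multiplicity one.

Let $K$ and $K'$ be as in \eqref{massbound}. If $\spt X_I$ meets $K$, then $\|X_I\|(K')\geq1/C_K$, and hence
\[\mu(K'\cap\{\Theta_T\in I\})\geq c/C_K.\]
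So a disjoint family of such sets $I$ has at most $C_K\mu(K')/c$ members. In particular, the image under $\Theta_T$ of the restriction of $\mu$ to $K\cap E_c(T)$ has finite support. Letting $c\to0$ and exhausting $M$ by compact sets, we find that $\Theta_T$ takes only countably many positive values $\lambda_j$ outside a $\mu$-null set. Set
\[X_j:=X_{\{\lambda_j\}},\qquad R:=\mathbf 1_{\{0\}}(\Theta_T)\,T.\]
Then $T=\sum_j\lambda_jX_j+R$, with local convergence in mass, and the count above gives the local finiteness. The current $R$ is closed by Proposition \ref{constancy}. Since $\Theta_R\leq\Theta_T$, we have $\Theta_R=0$ at $\|R\|$-almost every point. By \eqref{hausdorff}, $\CH^{2p}(E_c(R))=0$ for every $c>0$.
\end{proof}

\subsection{Proof of Theorem \ref{siu}}
From now on $p=1$. We first treat the diffuse part.

\begin{prop}\label{discrete}
If $\Theta_T=0$ at $\mu$-almost every point, then $E_c(T)$ is locally finite for every $c>0$.
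\end{prop}
\begin{proof}
Suppose that $E_c(T)$ has an accumulation point. Center the coordinates of Section \ref{local} there. Take $r_0$ so small that Lemma \ref{chirka} applies and $|\Phi|e^{\Lambda|\Phi|}\leq\frac12$ on $B\times B$. Choose distinct points $x_1,x_2,\ldots$ in $E_c(T)\cap B_{r_0/2}(0)$, and let $u_i$ be the function of Lemma \ref{chirka} with pole $x_i$. Define
\[w_k:=e^{2(u_1+\cdots+u_k)},\qquad I_k:=-S(d\zeta\w\eta_k\w d\eta_k).\]
Each $e^{u_i}$ is at most $\frac12$ and is Lipschitz with a uniform constant, and its square is $C^2$. Thus $|d\sqrt{w_k}|\leq Ck2^{-k}\leq C$, and the $w_k$ are weights with a common constant. We derive incompatible upper and lower bounds for $I_k$.

\emph{Upper bound.} The open set $O:=\{(x,y)\in B\times B:\max(|x|,|y|)>\frac32r_0\}$ contains $\spt d\zeta$. At each point of $O$, either $|x|\geq r_0$ or $|x-y|\geq r_0/2$. In the first case, $w_k\geq e^{-Ck}$ and $|dd^cu_i|\leq C$, so
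\[\rho_k|\beta_k|\leq Ck\sqrt{w_k}\leq Ck2^{-k}.\]
In the second case, $\rho_k\geq1/C$ and $|dd^cu_i|\leq Ce^{-2u_i}$, so $\rho_k|\beta_k|\leq Ck4^{-k}$. The sequence is therefore admissible on $O$. Since $\int_B\Theta_T\,d\mu=0$, Proposition \ref{flux} gives
\begin{equation}\label{upper}
I_k=o(k).
\end{equation}

\emph{Positivity away from the poles.} Fix $k$ and drop it from $w$, $\rho$, $\eta$, $\alpha$, $\beta$. On $\xi\times\xi'$, the form $\beta$ is $\beta(\xi)$ times the area form of the first factor, and $\beta(\xi)\geq0$ by Lemma \ref{chirka}. For a unit vector $E$,
\[Q^*\om_0(E,JE)=|LE|^2-|NE|^2\geq|LE|^2-C.\]
It follows that $\beta\w Q^*\om_0\geq-C\beta(\xi)$ and $\alpha\w\Om\geq\sigma_1+\beta(\xi)-C$. Also $\beta^2=0$, and $(Q^*\om_0)^2\geq-C(1+\sigma_1)$ by \eqref{second}. Together these give
\begin{equation}\label{positive}
\alpha^2\geq-C\big(1+\sigma_1+\beta(\xi)\big)\geq-C\,\alpha\w\Om-C'
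\end{equation}
almost everywhere over $B\times B$, with $C$ and $C'$ independent of $k$.

The only zeros of $\rho$ are the points $(x_i,x_i)$ with $i\leq k$. Fix a test function $\zeta_0:\BC^n\times\BC^n\to[0,1]$ equal to one near the origin. For small $t>0$, set
\[\zeta_{i,t}(x,y):=\zeta_0\Big(\frac{\Phi(x_i,x)}t,\frac{\Phi(x_i,y)}t\Big),\qquad I_{i,t}:=-S(d\zeta_{i,t}\w\eta\w d\eta).\]
The function $\chi_t:=\zeta-\sum_{i\leq k}\zeta_{i,t}$ takes values in $[0,1]$ and vanishes near the zeros of $\rho$. Stokes' theorem, \eqref{positive}, and Stokes' theorem again give
\[I_k-\sum_{i\leq k}I_{i,t}=4S(\chi_t\,\alpha^2)\geq-C\,\big|S(d(\chi_t\Om)\w\eta)\big|-C.\]
We have $|\eta|\leq C/|\Phi|$, and \eqref{mono} shows that $\iint|d\zeta_{i,t}|/|\Phi|\leq Ct^2$. Hence
\begin{equation}\label{lower}
I_k\geq\sum_{i\leq k}I_{i,t}-C-Ckt^2.
\end{equation}

\emph{Contribution of the poles.} Near $(x_i,x_i)$, use the coordinates $z=\Phi(x_i,x)/t$ and $z'=\Phi(x_i,y)/t$. Choose a sequence $t\to0$ along which, for each $i\leq k$, the rescalings of $V$ at $x_i$ converge as Radon measures. The limit defines a positive cycle $T_i$ in standard $\BC^n$ with $\|T_i\|(B_s(0))=\pi\Theta_T(x_i)s^2$ for all $s$. The rescalings of $S$ converge to $T_i\times T_i$ with locally bounded mass. In the same coordinates, $J$ converges smoothly to the standard structure, $\Phi/t$ converges smoothly to $z'-z$, and
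\[w/t^2\to\kappa_i|z|^2\quad\text{in }C^2_{\mathrm{loc}},\qquad\kappa_i:=\prod_{j\leq k,\ j\neq i}e^{2u_j(x_i)}>0.\]
So $\eta$ converges to $d^c\ell_0$ in $C^1_{\mathrm{loc}}$ away from the origin, where $\ell_0:=\frac12\log(|z'-z|^2+\kappa_i|z|^2)$. By Lemma \ref{residue}, $\lim I_{i,t}\geq4\pi^2c^2$. Now \eqref{lower} gives $I_k\geq4\pi^2c^2k-C$, which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{siu}]
Decompose $T$ as in Theorem \ref{decomp}, and let $\Sigma$ be the support of the integral cycle $\sum_{\lambda_j\geq c}X_j$. It is a $J$-holomorphic curve. It lies in $E_c(T)$, because $\Theta_T\geq\lambda_j$ on $\spt X_j$. We must show that $K\cap E_c(T)\setminus\Sigma$ is finite for every compact set $K$.

By local finiteness, there is a $c'\in(0,c)$ such that $\lambda_j\leq c'$ whenever $\lambda_j<c$ and $\spt X_j$ meets $K$. Put $\eps:=(c-c')/2$. By \eqref{massbound}, we can choose $l$ so that the Lelong numbers of $\sum_{j>l}\lambda_jX_j$ are less than $\eps$ on $K$. By Proposition \ref{discrete}, $\Theta_R<\eps$ at all but finitely many points of $K$. The integral cycle $\sum_{j\leq l}X_j$ has multiplicity one, so Theorem \ref{regularity} gives $\sum_{j\leq l}\Theta_{X_j}\leq1$ at all but finitely many points of $K$. At every other point $x\in K\setminus\Sigma$,
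\[\Theta_T(x)<\sum_{j\leq l}\lambda_j\Theta_{X_j}(x)+2\eps\leq c'+2\eps=c.\qedhere\]
\end{proof}

As a consequence, the unique tangent line found in \cite{Bel15} is tangent to an actual disk contained in the current.

\begin{cor}\label{disk}
Let $p=1$, and suppose that $\limsup_{y\to x,\,y\neq x}\Theta_T(y)=\Theta_T(x)>0$. Then, near $x$,
\[T=\Theta_T(x)\,[[\Delta]]+T',\]
where $\Delta$ is an embedded $J$-holomorphic disk through $x$ and $T'$ is a positive cycle with $\Theta_{T'}(x)=0$.
\end{cor}
\begin{proof}
For $0<c<\Theta_T(x)$, the point $x$ is an accumulation point of $E_c(T)$. By the preceding proof, $x\in\spt X_j$ for some $j$ with $\lambda_j\geq c$. By local finiteness, one such $j$ has $\lambda_j\geq\Theta_T(x)$. Since $\Theta_T(x)\geq\lambda_j\Theta_{X_j}(x)\geq\lambda_j$, equality holds throughout. Thus $\Theta_{X_j}(x)=1$, and $X_j$ is an embedded disk near $x$ by Allard's regularity theorem \cite[Section 8]{All72}. Take $T':=T-\lambda_jX_j$.
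\end{proof}

\subsection{Sharpness of hypotheses}

\subsubsection{Isolated points}
The locally finite set in Theorem \ref{siu} cannot be omitted. For $T=\frac1{2\pi}dd^c\log|z|$ in $\BC^2$, we have $E_1(T)=\{0\}$. Summing translates of this current with small coefficients shows that $\{\Theta_T>0\}$ can be a countable dense set. So the threshold $c>0$ is needed as well.

\subsubsection{Stationary currents}
The monotonicity formula alone does not imply Theorem \ref{siu}. The sum of two oriented $2$-planes that cross along a line is closed and stationary, and its set of points of density two is that line. This is exactly the configuration which the intersecting planes lemma excludes.

\section{\textbf{General calibrations of degree two}}

Let $\vph$ be a smooth $2$-form of comass at most one on a Riemannian manifold $(M,g)$ of any dimension. It need not be closed or non-degenerate. Positive $\vph$-cycles are defined as in Section 2.1, using the contact set $\CG(\vph)$. When $d\vph=0$, they are the real cycles of locally finite mass calibrated by $\vph$. Bellettini \cite{Bel14} observed that such a contact set is locally contained in that of an almost complex structure, and this lets us transfer our results.

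\begin{cor}[Calibrations of Degree Two]\label{degtwo}
Every positive $\vph$-cycle $T$ has a decomposition as in Theorem \ref{decomp}, in which the $X_j$ and $R$ are positive $\vph$-cycles. For each $c>0$, the set $E_c(T)$ is the union of a locally finite set and the support of an integral positive $\vph$-cycle. This support is a smooth surface outside a locally finite set.
\end{cor}
\begin{proof}
Replacing $M$ by $M\times\BR$ if necessary, we may assume that its dimension is even. Write $\vph(v,v')=g(Hv,v')$, where $H$ is skew-adjoint and $|H|\leq1$. The planes in $\CG(\vph)$ are the $v\w Hv$ with $|v|=1$ and $H^2v=-v$. Near a given point, the eigenspaces of $-H^2$ with eigenvalues sufficiently close to one span a smooth $H$-invariant subbundle. Put $J:=H(-H^2)^{-1/2}$ on this subbundle, and extend $J$ by any smooth orthogonal complex structure on the orthogonal complement. Every plane in $\CG(\vph)$ is then a complex line, so the results of Section 4 apply to $T$ near the point. The currents $X_I$ and $R$ are obtained by multiplying $T$ by non-negative functions of $\Theta_T$. They are therefore globally defined, independent of $J$, and $\vph$-positive.
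\end{proof}

\end{document}
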